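\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ot}{\tilde O}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Hh}{\widehat H}

\title{Dynamic Minimum Cut Against an Adaptive Adversary\\ in Polylogarithmic Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We maintain a $(1+\epsilon)$-approximate global minimum cut of a fully dynamic weighted graph in $\poly(\log n,1/\epsilon)$ worst-case time per update. The algorithm is correct with high probability against an adaptive adversary, even one that sees the reported cuts. Beimel, Kaplan, Mansour, Nissim, Saranurak, and Stemmer obtained $\Ot(n^{3/4})$ amortized time against an adaptive adversary. Against an oblivious adversary, the best published bound is $n^{o(1)}$ amortized time.

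Like Beimel et al., we hide the randomness of the algorithm using ideas from differential privacy. Their reduction restarts when its privacy budget runs out, which costs a polynomial factor. We keep one sample of the edges, choose a cut with the exponential mechanism, and resample only inside that cut. The budget of each edge is then renewed as fast as it is spent. We also show how to run this mechanism, over all cuts of a dynamic graph, in polylogarithmic time.
\end{abstract}

\section{Introduction}

Many fast dynamic algorithms work on a random sample of their input. Their analysis assumes an \emph{oblivious} adversary, who fixes all updates in advance. An \emph{adaptive} adversary chooses each update after seeing the earlier answers. It can learn which elements were sampled and steer the input to where the sample is misleading.

We study this issue for the global minimum cut. The adversary chooses a weighted undirected graph $G$, and the following two moves then alternate.
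\begin{enumerate}
\item The adversary inserts or deletes an edge. It has unlimited computing power and sees all earlier outputs, but not the memory or the running time of the algorithm.
\item The algorithm reports an approximate minimum cut of the current graph.
\end{enumerate}

Beimel et al.~\cite{BKM} gave a general reduction from the adaptive to the oblivious setting. The first item of their main theorem applies it to Thorup's algorithm~\cite{Tho} and estimates the minimum cut value within $1+\epsilon$ in $\Ot(n^{3/4})$ amortized time. Since then, subpolynomial time has been achieved for small cuts in unweighted graphs~\cite{JST,EHL26,EHLZ}, and for $(1+\epsilon)$-approximation against an oblivious adversary~\cite{EHL25,EHL26}. The oblivious algorithms sample the edges to make the minimum cut small. The reduction of~\cite{BKM} cannot protect this sample cheaply. Starting from preprocessing time $t_p$ and update time $t_u$, it gives update time about $\sqrt{t_pt_u}$, which is at least $\sqrt n$ when $t_p\ge n$.

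\paragraph{Notation.} The graph has $n$ vertices, initially $m$ edges, and minimum cut value $\lambda$. Weights are positive integers. The weights, $m$, and the number of updates are at most $n^{O(1)}$. The notation $\Ot$ hides $\poly(\log n,1/\epsilon)$ factors. A probability is \emph{negligible} if it is at most $n^{-a}$, for an arbitrarily large constant $a$ fixed in advance. The complementary event holds \emph{with high probability} (w.h.p.).

\subsection{Our Contributions}

\begin{theorem}\label{thm:main}
For every $\epsilon\in(0,1)$ there is a randomized algorithm that preprocesses a weighted graph in $\Ot(n+m)$ time and handles each edge insertion or deletion in $\poly(\log n,1/\epsilon)$ worst-case time. After each update it outputs a number $\tilde\lambda$ and holds a cut $S$. Against an adaptive adversary, w.h.p.\ at all times,
\[
\lambda\le \text{weight of } S\le\tilde\lambda\le(1+\epsilon)\lambda .
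\]
Membership in $S$ can be tested in $\Ot(1)$ time, and the edges crossing $S$ can be listed in $\Ot(1)$ time each. The adversary may see $S$.
\end{theorem}

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|l|}
\hline
Reference & Approx. & Graphs & Adversary & Update time\\ \hline\hline
\cite{Tho} & $1+\epsilon$ & weighted & oblivious & $\Ot(\sqrt n)$ worst-case\\
\cite{BKM} & $1+\epsilon$ & weighted & adaptive & $\Ot(n^{3/4})$ amortized\\
\cite{EHL26} & $1+\epsilon$ & weighted & oblivious & $n^{o(1)}$ amortized\\
\cite{EHLZ} & exact & unweighted, $\lambda\le n^{o(1)}$ & adaptive & $n^{o(1)}$ amortized\\ \hline
Theorem~\ref{thm:main} & $1+\epsilon$ & weighted & adaptive & $\Ot(1)$ worst-case\\ \hline
\end{tabular}
\caption{Fully dynamic global minimum cut, for constant $\epsilon$.}
\end{table}

The exponent of the logarithm is large, and we have not optimized it. The algorithm is Monte Carlo. A deterministic version would in particular decide connectivity deterministically in polylogarithmic worst-case time, which is open~\cite{MPY}. We use the recent minimum spanning forest algorithm of~\cite{MPY} as a black box. We do not improve the bounds of~\cite{BKM} for distances or effective resistances.

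\subsection{Technical Overview}

\subsubsection{Refreshing only the reported cut}

The idea of applying differential privacy to an algorithm's own randomness is due to Hassidim et al.~\cite{HKM}, and underlies~\cite{BKM}. We apply it separately to the coins of each edge. Given an edge sample $H$, we report a cut $S$ with probability proportional to $e^{-\beta H(S)}$, where $H(S)$ counts the sampled edges crossing $S$. This is the exponential mechanism~\cite{MT}.

Gupta et al.~\cite{GLM}, in their analysis of private set cover, observed that this mechanism leaks information about an element in proportion to the probability that the element is selected. They remove selected elements; we resample them. An edge is therefore resampled before much has been learned about it. Resampling also appears in~\cite{MoT} and in the adaptive sparsifiers of~\cite{BBG,Spa}. Here it is driven by the answers and not by the updates.

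A cut may have too many edges to resample. We keep nested samples whose rates double, and resample within the $j$th of them with probability $2^{-j}$. Section~\ref{sec:generic} shows that this suffices.

\subsubsection{Running the mechanism}

The mechanism must be implemented almost exactly, since any dependence on our data structures could leak information. In a greedy tree packing, each near-minimum cut crosses some tree at most twice~\cite{Kar00}. Our data structure can handle only cuts that cross a tree once. To close this gap we add a star to the graph and halve its weight until a small cut first appears. At that point every cut of non-negligible probability crosses some tree exactly once (Section~\ref{sec:app}).

\subsubsection{Counting the small cuts of a tree}

It remains to count the edges of a changing tree that define a cut of a given small size. As in~\cite{HLT}, a graph edge covers a tree path. One change to the tree can reroute very many such paths. We replace each path by two local paths, so that few paths use any tree edge. Sparse certificates in the style of~\cite{NI} guarantee that no small count changes. A related deferral of coverage information is used for $2$-edge connectivity in~\cite{MPY}. The construction is in Appendix~\ref{app:count}.

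\section{Preliminaries}

We assume that $n$ is large and $1/n\le\epsilon\le1/100$. For smaller $\epsilon$ we can afford to recompute from scratch. Fix a root $r\in V$. A \emph{cut} is a nonempty set $S\subseteq V\setminus\{r\}$. For a weighted graph or multigraph $X$, let $X(S)$ be the weight of the edges with exactly one endpoint in $S$. For an edge $g$ of a spanning tree $T$, let $S_g$ be the side of $T-g$ without $r$. We say that $T$ \emph{$1$-respects} the cuts $S_g$. A \emph{swap} replaces one edge of $T$ so that $T$ remains a spanning tree.

\begin{theorem}[Cut counting~\cite{KS}]\label{thm:count}
If the minimum cut value is $\lambda>0$, then for each half-integer $\alpha\ge1$ at most $n^{2\alpha}$ cuts have weight at most $\alpha\lambda$. Hence the bound $n^{3\alpha}$ holds for all real $\alpha\ge1$.
\end{theorem}

\begin{theorem}[Cut sampling~\cite{Kar99}]\label{thm:sample}
Let the edges of a graph have independent random weights in $[0,1]$. Suppose every cut has expected weight at least $y$, a large enough multiple of $\log n$. Then w.h.p.\ all cuts are within a factor $1\pm O(\sqrt{\log n/y})$ of their expectations.
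\end{theorem}

\begin{theorem}[Dynamic minimum spanning forest~\cite{MPY}]\label{thm:msf}
After near-linear initialization, a minimum spanning forest (MSF) can be maintained under edge insertions and deletions in polylogarithmic worst-case time. The algorithm is randomized and succeeds w.h.p.\ at each update.
\end{theorem}

Our edge keys are always distinct, so each MSF is unique and reveals nothing about the coins of this algorithm. By a union bound we treat it as error-free. Parallel edges are handled by inserting only the lightest copy.

\paragraph{Snapshots and dynamic trees.} We store memory in a balanced tree with path copying. At the cost of a logarithmic factor, any data structure can then be copied in constant time, and the copy (a \emph{snapshot}) can be updated separately. An MSF instance with fewer than $n$ vertices starts from a snapshot of one empty $n$-vertex instance, so its error is also negligible. We use top trees~\cite{AHLT} and Euler tour trees for the standard operations on dynamic trees: path updates, lowest common ancestors, tour order, and the size of and membership in $S_g$.

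\begin{lemma}\label{lem:list}
For a spanning tree $T$ under swaps and a multigraph $Y$ under edge updates, we can list the edges of $Y$ crossing any $S_g$ in $\Ot(1)$ time per edge, plus $\Ot(1)$. Updates take $\Ot(1)$ worst-case time.
\end{lemma}
\begin{proof}
Maintain the MSF of the disjoint union of $T$ and $Y$, giving the edges of $T$ the smallest keys. In a snapshot, delete $g$. Then repeatedly output and delete the replacement edge, until there is none.
\end{proof}

\section{A Generic Reduction with Local Refresh}\label{sec:generic}

This section is not specific to graphs. There are $n^{O(1)}$ steps and $n^{O(1)}$ \emph{items} in total. Item $e$ has \emph{size} $p_e=2^{-h_e}$, for an integer $0\le h_e\le L=O(\log n)$. In each step the adversary inserts and deletes items, and then makes at most $q=O(\log n)$ \emph{requests}, one after another. A request is a finite family of outcomes $o$, each with a set $Q(o)$ of current items and a real offset $\pi(o)$. The algorithm holds a hidden sample $H$ of the items and answers according to
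\begin{equation}\label{eq:em}
\Pr[o\mid H]\ \propto\ \exp\bigl(-\beta(|Q(o)\cap H|+\pi(o))\bigr).
\end{equation}
For a set of items $Q$, put $\mu_j(Q)=\sum_{e\in Q}\min\{1,2^jp_e\}$.

\begin{theorem}\label{thm:generic}
There is a constant $C$ such that the following holds for $1/n\le\eta\le1/10$, $0<\beta\le\eta/(C\log^2n)$, and $c\ge C\eta^{-2}\log n$. The algorithm below maintains sets $H=H^0\subseteq H^1\subseteq\dots\subseteq H^L$, where $H^L$ contains all current items, with these properties against every adversary.
\begin{enumerate}
\item (Accuracy.) Fix a moment just before or just after a request, an index $j$, and a number $M\ge c/2$. Let $Q$ be a set of current items determined by the transcript so far. Both of the following events have negligible probability:
\[
\{\mu_j(Q)\le M,\ |Q\cap H^j|\ge(1+4\eta)M\},\qquad
\{\mu_j(Q)\ge M,\ |Q\cap H^j|\le(1-4\eta)M\}.
\]
\item (Time.) Suppose that w.h.p.\ every answer $o$ has $\mu_0(Q(o))\le2c$. Suppose also that each set $Q(o)\cap H^j$ can be listed, in $\Ot(1)$ time per item, from a snapshot taken when $o$ is returned. Then w.h.p., in every step, refreshing takes $\Ot(c)$ time and moves $\Ot(c)$ items between the sets.
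\end{enumerate}
\end{theorem}

\paragraph{Algorithm description.} A new item $e$ receives fair coins numbered $1,\dots,h_e$. Its \emph{level} is the largest index of a coin showing tails, or $0$ if there is none. The set $H^j$ consists of the items of level at most $j$. Thus a new item lies in $H^j$ with probability $\min\{1,2^jp_e\}$. A \emph{refresh of depth $J$} of an item tosses again all its coins of index at most $J$.

After answering a request in step $t$ with outcome $o$, the algorithm launches at most one \emph{job}. The job has depth $J\in\{1,\dots,L\}$ with probability $2^{-J}$, and with the remaining probability there is no job. The job gives each $e\in Q(o)$ an independent uniform \emph{due step} in $\{t+2^J+1,\dots,t+2^{J+1}\}$. In that step it performs a refresh of depth $J$ on $e$, unless $e$ has been deleted or has had a deeper refresh since the launch. Within a step, refreshes come after the adversary's updates and before its requests, and jobs act in order of launch.

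The \emph{transcript} consists of the adversary's coins, updates and requests, together with all answers, depths and due steps. The adversary may see all of it. The transcript determines the time and depth of every refresh.

\paragraph{Update time.} We prove part 2 using part 1, whose proof does not depend on the implementation.

We store levels and not coins. Call a refresh of depth $J$ \emph{visible} if the item has level at most $J$ at that time. An invisible refresh leaves the level unchanged. After a visible one, the new level depends only on the new tosses. So it suffices to perform the visible refreshes.

A job of depth $J$ visibly refreshes a surviving item $e\in Q(o)$ if and only if $e$ had level at most $J$ at the launch and has had no visible deeper refresh since. Indeed, if there has been no deeper refresh, the coins above $J$ are unchanged and the claim is clear. Otherwise the job skips $e$. In that case, if $e$ had level at most $J$ at the launch, the first deeper refresh was visible, so the stated condition fails too.

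The job therefore uses its first $2^J$ steps to list $Q(o)\cap H^J$ from a snapshot, and draws due steps only for the listed items. Time stamps of visible refreshes tell it which of them to skip. Since $\mu_J(Q(o))\le2^{J+1}c$, part 1 shows that w.h.p.\ the list has at most $2^{J+2}c$ items. By Chernoff bounds, w.h.p.\ $O(c)$ of them are due in any one step, and $O(\log n)$ jobs of each depth are active at any time. This proves part 2.

\paragraph{Accuracy against an adaptive adversary.} Fix the moment in part 1 and an item $e$. Let $s$ be a request made in the lifetime of $e$, with answer $o_s$. Define:
\begin{itemize}
\item $Z_s$, the indicator that $e\in H$ when $s$ is answered;
\item $\chi_s$, the indicator that $e\in Q(o_s)$;
\item $a_s$, the probability that $e\in Q(o)$ when $o$ is drawn from \eqref{eq:em} with sample $H\setminus\{e\}$.
\end{itemize}
Put $x=e^{-\beta}$. Adding $e$ to the sample multiplies by $x$ the weights of the outcomes that contain it. Hence
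\begin{equation}\label{eq:ratio}
\Pr[o_s\mid H]=\Pr[o_s\mid H\setminus\{e\}]\,(1+\theta_sZ_s),\qquad 1+\theta_s=\frac{x^{\chi_s}}{1-(1-x)a_s}.
\end{equation}
Call $\omega_s=a_s+\chi_s$ the \emph{exposure} of $e$ at $s$. Since $1-x\le\beta\le1/2$, we have $|\theta_s|\le2\beta\omega_s$.

Let $A$ be a large multiple of $\log n$. Call $e$ \emph{safe} if the following holds up to the fixed moment, for every $j\in\{1,\dots,L\}$. Every run of consecutive requests in the lifetime of $e$ that is not interrupted by a refresh of $e$ of depth at least $j$ has total exposure at most $2^jA$. The numbers $\theta_s$ and $\omega_s$, and hence safety, are determined by the transcript and the coins of the \emph{other} items.

\begin{lemma}\label{lem:safe}
The probability that $e$ is unsafe is negligible.
\end{lemma}
\begin{proof}
Fix $j$ and put $u=2^{-j}\le1/2$. Let $b_s$ indicate that $\chi_s=1$ and that request $s$ launches a job of depth $j$. Condition on everything before the answer to $s$, including all coins. By \eqref{eq:ratio}, the probability $\rho$ that $\chi_s=1$ is at least $xa_s\ge a_s/2$. Using $(1-u)e^{u/4}\le1-u/2$, we get
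\[
\Ex\bigl[(1-b_s)e^{u\omega_s/4}\bigr]=e^{ua_s/4}\bigl(1-\rho+\rho(1-u)e^{u/4}\bigr)\le e^{ua_s/4}(1-\rho u/2)\le1 .
\]
So the products of these variables, starting from any fixed request, form a nonnegative supermartingale. By the maximal inequality, exposure $2^jy$ accumulates with all $b_s=0$ with probability at most $e^{-y/4}$.

If $b_s=1$, then $e$ has a refresh of depth at least $j$ within $2^{j+1}$ steps, unless it is deleted. In an uninterrupted run, therefore, $b_s=0$ except in the last $2^{j+1}+1$ steps. Those steps contribute exposure at most $6q2^j$. Take $y=A-6q$, and a union bound over $j$ and the first request of the run.
\end{proof}

\begin{lemma}\label{lem:post}
Condition on the transcript and on all tosses of the other items, up to the fixed moment. If $e$ is present and safe, then the probability that $e\in H^j$ is $(1\pm\eta)\min\{1,2^jp_e\}$.
\end{lemma}
\begin{proof}
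The probability of an execution depends on the values of $e$'s tosses only through the factors \eqref{eq:ratio}. So the conditional law of these tosses is the uniform law reweighted by $\prod_s(1+\theta_sZ_s)$. We may assume $h_e\ge1$. Consider the last time all coins of $e$ were tossed. Factors from earlier requests involve only earlier tosses, and can be dropped. Let $W$ be the product over the later requests. In the rest of this proof, probabilities refer to the uniform law.

For later times $s<s'$, let $D(s,s')<h_e$ be the greatest depth of a refresh of $e$ between them, or $0$ if there is none. Let $E$ be the event that $e\in H^j$ at the fixed moment. For requests $s_1<\dots<s_t$, with $s_{t+1}$ denoting the fixed moment,
\[
\Pr[Z_{s_1}=\dots=Z_{s_t}=1\mid E]\le\prod_{i=1}^t2^{-D(s_i,s_{i+1})}.
\]
Indeed, $Z_{s_i}=1$ requires the first $D(s_i,s_{i+1})$ coins held at time $s_i$ to show heads. These tosses are overwritten before $s_{i+1}$. They are thus distinct for distinct $i$, and independent of $E$.

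Fix $s'$. The requests $s$ with $D(s,s')=i$ form a run with no refresh of depth at least $i+1$. By safety and the bound on $\beta$,
\[
\sum_{s<s'}|\theta_s|\,2^{-D(s,s')}\le2\beta\sum_{i=0}^{L-1}2^{-i}\,2^{i+1}A=4\beta LA\le\eta/8 .
\]
Expand the product $W$, and sum each term of degree $t$ over $s_1$, then $s_2$, and so on. This gives
\[
|\Ex[W\mid E]-1|\le\sum_{t\ge1}(\eta/8)^t\le\eta/4 .
\]
For $j=L$ the event $E$ is certain, so also $|\Ex[W]-1|\le\eta/4$. The reweighted probability of $E$ is $\Pr[E]\,\Ex[W\mid E]/\Ex[W]=(1\pm\eta)\Pr[E]$.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem~\ref{thm:generic}]
Put $N=|Q\cap H^j|$, $N_e=|(Q\setminus\{e\})\cap H^j|$, and $\mu=\mu_j(Q)$. Let $\delta$ be the sum over all items of the probability of being unsafe. It is negligible by Lemma~\ref{lem:safe}. Any event defined by $Q$, $\mu$ and $N_e$ is determined by the conditioning in Lemma~\ref{lem:post}.

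Let $u_t=\Pr[\mu\le M,\ N\ge t]$. Lemma~\ref{lem:post} and $N_e\le N$ give
\[
(t+1)u_{t+1}\le\sum_e\Pr[e\in Q\cap H^j,\ \mu\le M,\ N_e\ge t]\le(1+\eta)Mu_t+\delta .
\]
For $t\ge(1+2\eta)M$ this implies $u_{t+1}\le(1-\eta/2)u_t+\delta$.

Let $v_t=\Pr[\mu\ge M,\ N\le t]$. In the same way,
\[
tv_t\ge\sum_e\Pr[e\in Q\cap H^j,\ \mu\ge M,\ N_e\le t-1]\ge(1-\eta)Mv_{t-1}-\delta .
\]
For $1\le t\le(1-2\eta)M$ this implies $v_{t-1}\le(1-\eta)v_t+\delta$.

Each recurrence applies at least $\eta M$ times before $t$ reaches $(1\pm4\eta)M$. Both events in part 1 therefore have probability at most $e^{-\eta^2M/2}+2\delta/\eta$, which is negligible.
\end{proof}

\section{Application to Dynamic Minimum Cut}\label{sec:app}

The items will be parallel copies of the edges of $G$, so the sample $H$ is an unweighted multigraph. We define the requests, show how to answer them, and then apply Theorem~\ref{thm:generic}.

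\paragraph{Parameters.} Let $C_0$ be a large constant. Let $c=\Theta(\epsilon^{-2}\log^5n)$ be a power of two, with a constant that is large in terms of $C_0$. Put
\[
\gamma=C_0\sqrt{\frac{\log n}{c}},\quad \beta=\frac1{4\gamma c},\quad \Delta=\frac{C_0\ln n}{\beta},\quad I=\lceil\log_2(cn)\rceil,\quad c_i=c-10i\Delta .
\]
Then $10(I+1)\Delta\le\epsilon c$, $\gamma\le1/20$, and $\beta\ge24\ln n/c$. The hypotheses of Theorem~\ref{thm:generic} on $\beta$ and $c$ hold with $\eta=\epsilon$.

\subsection{The Requests}

For $-1\le i\le I$, let $H_i$ be $H$ together with an edge of weight $c/2^i$ from $r$ to every other vertex. Thus $H_i(S)=H(S)+c|S|/2^i$. Let $\lambda_i$ be the minimum cut value of $H_i$.

For $0\le i\le I$, \emph{request $i$} returns a cut $S$ with weight $e^{-\beta H_i(S)}$, or the symbol $\bot$ with weight $e^{-\beta c_i}$. This has the form \eqref{eq:em}, where $Q(S)$ is the set of items crossing $S$ and $Q(\bot)=\emptyset$.

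Call $H$ \emph{$i$-ready} if $\lambda_{i-1}\ge c_{i-1}-\Delta$. It is always $0$-ready, since $\lambda_{-1}\ge2c$. For a graph $X$, let $\Phi(X)$ be the minimum, over partitions of $V$ into $p+1\ge2$ parts, of the weight between the parts divided by $p$. Clearly $\Phi(X)$ is at most the minimum cut value.

\begin{lemma}\label{lem:request}
(a) If $\lambda_i<c_i-\Delta$, then request $i$ returns $\bot$ with negligible probability.

(b) If $H$ is $i$-ready, then $\Phi(H_i)\ge(c_i+9\Delta)/2\ge c/4$, and request $i$ returns a cut with $H_i(S)>c_i+\Delta$ with negligible probability.
\end{lemma}
\begin{proof}
In (a), the weight of $\bot$ is at most $e^{-\beta\Delta}=n^{-C_0}$ times that of a minimum cut.

For (b), take a partition whose parts not containing $r$ are $S_1,\dots,S_p$. The weight between its parts is at least
\[
\sum_{j=1}^p\Bigl(\frac{H(S_j)}2+\frac{c|S_j|}{2^i}\Bigr)=\frac12\sum_{j=1}^pH_{i-1}(S_j)\ge\frac{p\,(c_i+9\Delta)}2 .
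\]
This bounds $\Phi(H_i)$ and gives $\lambda_i\ge c/4$. By Theorem~\ref{thm:count}, at most $n^{12y/c}$ cuts have $H_i(S)\le y$. Relative to $\bot$, the cuts above $c_i+\Delta$ have total weight at most
\[
\sum_{j\ge0}n^{12(c_i+\Delta+j+1)/c}\,e^{-\beta(\Delta+j)}\le n^{24-C_0}\sum_{j\ge0}e^{-\beta j/2},
\]
which is negligible.
\end{proof}

\subsection{Answering the Requests}

The following lemma is proved in Appendix~\ref{app:count}.

\begin{lemma}\label{lem:cover}
Let $K\ge1$ be an integer. Let an initially empty multigraph $Y$ and a spanning tree $T$ on the same vertices undergo $n^{O(1)}$ edge updates and swaps. With $\poly(K,\log n)$ worst-case time per operation, we can, for any $j\le K$, count the edges $g\in T$ with $Y(S_g)=j$ and pick a uniformly random one.
\end{lemma}

\begin{lemma}\label{lem:sampler}
For each $i$ there is a data structure that handles updates to $H$ in $\Ot(1)$ worst-case time. For any fixed update sequence, w.h.p.\ over its initial randomness, the following holds. Whenever $H$ is $i$-ready, it answers request $i$ in $\Ot(1)$ time, with negligible error in total variation. A cut is returned as $S_g$ in one of $\Ot(1)$ maintained trees, each of which undergoes $\Ot(1)$ swaps per update.
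\end{lemma}
\begin{proof}
At initialization we turn the star into an unweighted multigraph. If $2^i\le c$, take $c/2^i$ copies of each star edge. Otherwise keep each star edge independently with probability $c/2^i$. Let $\Hh$ be $H$ together with these edges, and let $\hat m=n^{O(1)}$ bound its number of edges. By Lemma~\ref{lem:request}(b) and Theorem~\ref{thm:sample}, w.h.p.\ whenever $H$ is $i$-ready,
\begin{equation}\label{eq:approx}
\Hh(S)=(1\pm\gamma)H_i(S)\quad\text{for all cuts }S .
\end{equation}
The weight between the parts of a partition is half the sum of their cut values. Hence $\Phi(\Hh)\ge\Phi_0:=(1-\gamma)(c_i+9\Delta)/2$.

\emph{Maintaining the trees.} We use the greedy packing of~\cite{TK,Tho}, and recall its analysis. Put $k=\lceil c\ln\hat m/\gamma^2\rceil$. For $j=1,\dots,k$, let $T_j$ be the minimum spanning tree of $\Hh$ where the key of an edge is its \emph{load}, the number of earlier trees containing it. Ties are broken by fixed identifiers. To keep the trees spanning we add a dummy star with initial load $k$. It is unused when $\Hh$ is connected.

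Compare the packings with and without an edge $e$. We claim that after any number of trees, the load of each $f\ne e$ is no larger when $e$ is present. In the induction step, only an edge $f$ with equal loads needs attention. With $e$ present, the set of edges with keys smaller than that of $f$ is a superset of what it is without $e$. So if $f$ is chosen with $e$ present, it is also chosen without $e$, which proves the claim. The total load is the same in both packings, so after $j$ trees at most $j$ other loads differ. An update thus changes $O(k)$ keys for each tree, and causes $O(k)$ swaps in it. We maintain each tree by Theorem~\ref{thm:msf}. For each tree we apply Lemmas~\ref{lem:list} and~\ref{lem:cover} with $Y=\Hh$ and $K=2c$.

\emph{The relevant cuts are $1$-respected.} Suppose $H$ is $i$-ready. Give each edge of $\Hh$ length $(1+\gamma)^{\text{load}}$, and let $\Psi$ be the total length. The next tree is a minimum spanning tree for these lengths. For any $y$, it has $p$ edges longer than $y$, where $p+1$ is the number of components formed by the edges of length at most $y$. The graph has at least $p\Phi_0$ edges longer than $y$. Integrating over $y$ shows that the tree has length at most $\Psi/\Phi_0$. So each tree multiplies $\Psi$ by at most $1+\gamma/\Phi_0$. As $\Phi_0\le c$, every final load is at most
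\[
\frac{\ln\hat m+\gamma k/\Phi_0}{\ln(1+\gamma)}\le\frac{(1+\gamma)^2k}{\Phi_0}.
\]
Let $H_i(S)\le c_i+\Delta$. Then $\Hh(S)\le(1+\gamma)(c_i+\Delta)\le K$. The average number of edges of a tree that cross $S$ is at most
\[
2\cdot\frac{(1+\gamma)^3}{1-\gamma}\cdot\frac{c_i+\Delta}{c_i+9\Delta}\le2\cdot\frac{1+5\gamma}{1+4\Delta/c}<2 .
\]
Hence some tree $1$-respects $S$.

\emph{Sampling.} Use Lemma~\ref{lem:cover} to draw a proposal. It is either $\bot$, with weight $e^{-\beta c_i}$, or a pair of a tree and one of its edges $g$ with $\Hh(S_g)\le K$, with weight $e^{-\beta\Hh(S_g)}$. For $S=S_g$, list the crossing edges of $\Hh$. From them and $|S|$, compute $H_i(S)$ and the number $\nu(S)$ of trees that $1$-respect $S$. Accept $\bot$ with probability $e^{-1}$, and accept $S$ with probability
\[
\frac{\exp\bigl(\beta(\Hh(S)-H_i(S))-1\bigr)}{\nu(S)} .
\]
By \eqref{eq:approx}, $|\Hh(S)-H_i(S)|\le4\gamma c=1/\beta$. So this is a probability, and it is at least $e^{-2}/k$. We repeat until a proposal is accepted, which w.h.p.\ takes $O(k\log n)$ trials.

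The result has the law of request $i$, conditioned on a family of outcomes that contains $\bot$ and all cuts with $H_i(S)\le c_i+\Delta$. By Lemma~\ref{lem:request}(b), this conditioning has negligible effect. So does computing all weights and probabilities to $O(\log n)$ significant bits.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Testing one threshold.} Fix $\tau>0$, and choose $L=O(\log n)$ so that $2^L$ exceeds the number of edges at all times. For an edge of weight $w$, round $\min\{cw/\tau,2c\}$ up to a multiple of $2^{-L}$. Write the result as a sum of at most $2c+L$ sizes from $\{1,\frac12,\dots,2^{-L}\}$, and create one item for each. For every cut $S$, the total size $\mu(S)=\mu_0(Q(S))$ satisfies
\begin{equation}\label{eq:mass}
\min\{c\,G(S)/\tau,\,2c\}\le\mu(S)\le c\,G(S)/\tau+1 .
\end{equation}
Each update of $G$ is one step of Section~\ref{sec:generic}, and the first step inserts the initial graph. In each step the tester makes requests $0,1,\dots,I$, stopping as soon as a cut is returned. The sample $H$ does not change between these requests.

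We first analyze the \emph{ideal} execution, in which requests are answered exactly by \eqref{eq:em}.

\begin{lemma}\label{lem:test}
In the ideal execution, w.h.p.\ the following hold in every step.
\begin{enumerate}
\item $H$ is $i$-ready whenever request $i$ is made.
\item A returned cut $S$ has $\mu(S)\le2c$ and $G(S)\le(1+7\epsilon)\tau$.
\item If $\lambda\le(1-7\epsilon)\tau$, then a cut is returned.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem:request}(a).

For the second, Lemma~\ref{lem:request}(b) gives $H(S)\le c+\Delta\le(1-4\epsilon)M$ for $M=(1+7\epsilon)c$. Just after the request, $Q(S)$ is determined by the transcript. Theorem~\ref{thm:generic} therefore gives $\mu(S)<M<2c$ w.h.p. Now apply \eqref{eq:mass}.

For the third, let $S^*$ be the lexicographically first minimum cut of $G$. It is determined by the transcript, and $\mu(S^*)\le(1-6\epsilon)c$ by \eqref{eq:mass}. Theorem~\ref{thm:generic} gives $H(S^*)\le(1-2\epsilon)c$ w.h.p. Hence $\lambda_I\le(1-2\epsilon)c+1<c_I-\Delta$. By Lemma~\ref{lem:request}(a), request $I$ w.h.p.\ returns a cut if it is reached.
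\end{proof}

\paragraph{Combining thresholds.} Run independent testers for $\tau=\frac12(1+\epsilon)^j$, $j=0,1,\dots$, until $(1-7\epsilon)\tau$ exceeds the largest possible total weight. There are $O(\epsilon^{-1}\log n)$ of them. Lemma~\ref{lem:test} applies to each, since the other testers can be regarded as part of its adversary.

Take the smallest $\tau$ that returns a cut, and report that cut $S$. If $\tau=1/2$, then $G(S)<1$, so $G(S)=\lambda=0$ and we output $0$. Otherwise we output $\tilde\lambda=(1+7\epsilon)\tau\ge G(S)$. The preceding tester returned no cut, so $\lambda>(1-7\epsilon)\tau/(1+\epsilon)$. Thus $\tilde\lambda\le(1+17\epsilon)\lambda$, and we rescale $\epsilon$.

\paragraph{Implementation and update time.} Each tester answers its requests by Lemma~\ref{lem:sampler}. For each of its trees and each $j\le L$, it keeps the structure of Lemma~\ref{lem:list} with $Y=H^j$. This provides the listing needed in part 2 of Theorem~\ref{thm:generic}. With $j=L$ it also lists the edges of $G$ that cross $S$, which we output in sorted order.

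Lemma~\ref{lem:sampler} assumes a fixed update sequence, so we compare with the ideal execution. Run the samplers alongside that execution. Their inputs are then independent of their initial randomness. By Lemmas~\ref{lem:sampler} and~\ref{lem:test}, each of their $n^{O(1)}$ answers can be coupled to equal the ideal answer, except with negligible probability. The refreshes and all outputs depend on an answer only through the set $S$, and not through the tree representing it. So w.h.p.\ the real execution coincides with the ideal one.

In one step, the update of $G$ and the refreshes change $\Ot(1)$ items in each tester. Each change and each request costs $\Ot(1)$ time. The bound on the number of refreshes holds w.h.p., and we make the time bound unconditional by aborting if it is exceeded. Preprocessing inserts the stars and the initial items one at a time, in $\Ot(n+m)$ total time. \qed

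\begin{thebibliography}{99}\small
\bibitem{AHLT} S. Alstrup, J. Holm, K. de Lichtenberg, M. Thorup. Maintaining information in fully dynamic trees with top trees. \emph{ACM Trans. Algorithms}, 2005.
\bibitem{BKM} A. Beimel, H. Kaplan, Y. Mansour, K. Nissim, T. Saranurak, U. Stemmer. Dynamic algorithms against an adaptive adversary: generic constructions and lower bounds. STOC 2022. arXiv:2111.03980.
\bibitem{BBG} A. Bernstein, J. van den Brand, M. Probst Gutenberg, D. Nanongkai, T. Saranurak, A. Sidford, H. Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. ICALP 2022.
\bibitem{EHL25} A. El-Hayek, M. Henzinger, J. Li. Fully dynamic approximate minimum cut in subpolynomial time per operation. SODA 2025.
\bibitem{EHL26} A. El-Hayek, M. Henzinger, J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026. arXiv:2512.13105.
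\bibitem{EHLZ} A. El-Hayek, M. Henzinger, D. R. Lolck, D. W. Zheng. Fully dynamic exact minimum cut in graphs with low edge connectivity. arXiv:2612.37916, 2026.
\bibitem{GLM} A. Gupta, K. Ligett, F. McSherry, A. Roth, K. Talwar. Differentially private combinatorial optimization. SODA 2010.
\bibitem{HKM} A. Hassidim, H. Kaplan, Y. Mansour, Y. Matias, U. Stemmer. Adversarially robust streaming algorithms via differential privacy. NeurIPS 2020.
\bibitem{HLT} J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. \emph{J. ACM}, 2001.
\bibitem{JST} W. Jin, X. Sun, M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024.
\bibitem{Kar99} D. Karger. Random sampling in cut, flow, and network design problems. \emph{Math. Oper. Res.}, 1999.
\bibitem{Kar00} D. Karger. Minimum cuts in near-linear time. \emph{J. ACM}, 2000.
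\bibitem{KS} D. Karger, C. Stein. A new approach to the minimum cut problem. \emph{J. ACM}, 1996.
\bibitem{MT} F. McSherry, K. Talwar. Mechanism design via differential privacy. FOCS 2007.
\bibitem{MPY} S. Meierhans, M. Probst Gutenberg, Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. arXiv:2610.00491, 2026.
\bibitem{MoT} R. Moser, G. Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM}, 2010.
\bibitem{NI} H. Nagamochi, T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. \emph{Algorithmica}, 1992.
\bibitem{OvL} M. Overmars, J. van Leeuwen. Worst-case optimal insertion and deletion methods for decomposable searching problems. \emph{Inf. Process. Lett.}, 1981.
\bibitem{Spe} J. Spencer. Minimal scrambling sets of simple orders. \emph{Acta Math. Acad. Sci. Hungar.}, 1971.
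\bibitem{Tho} M. Thorup. Fully-dynamic min-cut. \emph{Combinatorica}, 2007.
\bibitem{TK} M. Thorup, D. Karger. Dynamic graph algorithms with applications. SWAT 2000.
\bibitem{Spa} Adaptive sparsifier revisited: $(1\pm\epsilon)$-approximate, fast, and simple. arXiv:2612.15095, 2026.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:cover}}\label{app:count}

We represent each edge of $Y$ by one or two paths in $T$. Let $\mathrm{val}(g)$ be the number of these paths that contain $g$. We will keep $\mathrm{val}(g)\le\poly(K,\log n)$ and
\begin{equation}\label{eq:val}
\min\{\mathrm{val}(g),K+1\}=\min\{Y(S_g),K+1\}\quad\text{for all }g\in T .
\end{equation}
The paths come from deletion-only structures called \emph{blocks}. Put $\kappa=2K+1$, and let $d=\poly(K,\log n)$ be a parameter fixed below.

\subsection{Blocks}

\paragraph{Pieces.} A block is built from a set $B$ of edges of $Y$ and the current tree. Each edge has two \emph{ends}, located at its endpoints. We partition the ends into \emph{pieces} by a bottom-up pass over $T$. Each vertex merges, one at a time, the groups passed up by its children and its own ends. Whenever the merged group reaches $d$ ends, it becomes a piece. The remainder is passed up, and at the root it forms a last piece.

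Each piece has fewer than $2d$ ends, and there are at most $2|B|/d+1$ pieces. The \emph{span} of a piece is the smallest subtree containing its ends. Spans are edge-disjoint, because at most one group is passed along each tree edge. The pass is carried out on $T$ compressed to the ends and their lowest common ancestors, in $\Ot(|B|)$ time. Let $X$ be the multigraph with the pieces as vertices and $B$ as edges.

\paragraph{Certificates.} Label the pieces by distinct strings of $z=O(\log n)$ bits. Consider the $z+2$ masks given by the all-zero string, the all-one string, and the unit vectors. Each mask orders the pieces lexicographically by the exclusive-or of label and mask. These orders have two properties (compare~\cite{Spe}):
\begin{itemize}
\item any two pieces appear in both relative orders;
\item for distinct pieces $P,P',P''$, some order puts $P''$ after both $P$ and $P'$.
\end{itemize}
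Indeed, $P''$ follows $P$ exactly when its masked label has a $1$ at the first position where their labels differ. The masks take every pattern on any one or two positions.

For each order, give a non-loop edge of $X$ the position of its later endpoint as its key, breaking ties by identifiers. Let $X_1$ be $X$ without loops. For $j=1,\dots,\kappa$, let $F_j$ be the MSF of $X_j$, and put $X_{j+1}=X_j-F_j$. An edge in any of these forests, for any order, is a \emph{certificate edge}. There are at most $2(z+2)\kappa|B|/d$ of them.

\paragraph{Paths.} A loop of $X$ is represented by the tree path between its ends. Now let $e$ be neither a loop nor a certificate edge, with ends $x\in P$ and $y\in P'$. Fix an order in which $P'$ precedes $P$. By the cycle property, each $F_j$ has a path from $P$ to $P'$ whose other pieces all precede $P$. Let $f_j$ be its first edge, and let $x_j$ be the end of $f_j$ in $P$.

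Direct each edge of $T$ toward the side containing the majority of $x_1,\dots,x_\kappa$. No vertex has two outgoing edges, so all edges point toward one vertex $x^*$. It lies in the span of $P$. Define $y^*$ symmetrically. We represent $e$ by the tree paths from $x$ to $x^*$ and from $y$ to $y^*$. The whole construction takes $|B|\poly(K,\log n)$ time.

\paragraph{Updates.} An edge deleted from $Y$ is deleted from $X$, and we update the forests by Theorem~\ref{thm:msf}. A replacement edge that enters $F_j$ leaves $X_{j+1}$. So each $X_j$ only loses edges, at most one per deletion.

When a swap removes an edge in the span of a living piece, that piece \emph{dies}, and its incident edges are deleted from $X$. To find the piece, the block keeps its own snapshot of $T$ with the spans labelled, and applies the swaps to it. Spans of living pieces never change.

Initially, all non-certificate edges of $B$ are \emph{eligible}. An edge loses eligibility permanently when it is deleted from $X$, or when an edge incident to one of its pieces enters or leaves a forest. In particular, certificate edges are never eligible. One operation deletes at most $2d$ edges from $X$. It therefore takes $\poly(K,\log n)$ time and makes at most $D=O(d^2\kappa z)$ edges ineligible.

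\begin{lemma}\label{lem:block}
Let $g\in T$, and suppose at most $K$ certificate edges of a block cross $S_g$. For each eligible edge $e$ of the block, the number of paths of $e$ that contain $g$ is $1$ if $e$ crosses $S_g$, and $0$ otherwise.
\end{lemma}
\begin{proof}
This is clear for loops. Otherwise let $e$ have ends $x\in P$ and $y\in P'$. The edge $g$ lies in the span of at most one living piece $P''$. Every other living piece has all its ends on one side of $S_g$.

Suppose first that $P''\notin\{P,P'\}$, or that there is no such piece. Then neither path of $e$ contains $g$. Choose an order in which $P''$, if it exists, follows $P$ and $P'$. Since $e$ is in no forest, the forests contain $\kappa$ edge-disjoint paths from $P$ to $P'$ that avoid $P''$. One of them has no edge crossing $S_g$. So $x$ and $y$ are on the same side.

By symmetry, it remains to treat $P''=P$. Use the order that defined $x^*$. We claim that the current path from $P$ to $P'$ in $F_j$ still starts with $f_j$. Consider the components of $X_j$ restricted to the pieces before $P$. The forest $F_j$ spans each of them, and has exactly one edge from $P$ to each component adjacent to $P$ in $X_j$. These forest edges are unchanged since the construction, because $e$ is eligible. The current component of $P'$ is adjacent to $P$ through $e$, so it receives one of them. It is contained in the original component of $P'$, which received only $f_j$. This proves the claim.

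At least $K+1$ of these $\kappa$ edge-disjoint paths have no edge crossing $S_g$. So a majority of the $x_j$ are on the side of $y$. The span of $P$ is unchanged, so $x^*$ is on that side too. Hence the path from $x$ to $x^*$ contains $g$ exactly when $e$ crosses $S_g$. The path from $y$ to $y^*$ lies in the span of $P'$ and avoids $g$.
\end{proof}

\subsection{Scheduling the Blocks}

We use a background rebuilding scheme in the style of~\cite{OvL}. Each operation is one \emph{round}. Every edge of $Y$ is \emph{owned} by exactly one block, which supplies its paths.

At the beginning of each round we start a block of rank $0$, which is complete when the round ends. It owns the edge inserted in this round, if any, and the edges \emph{released} in this round, as defined below. We will show that it owns at most $R=\poly(K,\log n)$ edges. A block of rank $0$ has no certificate. It represents each edge by its tree path, recomputed after every swap.

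Blocks of each rank $\ell-1$ are paired consecutively. At the end of the round in which both members of a pair are complete, their \emph{parent} of rank $\ell$ starts. Its set $B$ consists of the edges they own at that time, so $|B|\le2^\ell R$. The parent goes through three phases of $2^\ell$ rounds each.
\begin{enumerate}
\item It is built from a snapshot during the first half of the phase. During the second half it processes the missed operations at double speed.
\item At an even pace, it releases the edges that were ineligible at the end of phase 1. From this phase on, it processes each operation at once, and immediately releases any edge that loses eligibility.
\item It takes over the edges still owned by its children, $R$ per round. These edges are eligible. The block is then complete, and its children are discarded.
\end{enumerate}
To \emph{release} an edge means to hand it to the current block of rank $0$, if it is owned by the releasing block or one of its children. Otherwise nothing happens. Thus a block of positive rank owns only edges that are eligible in it.

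\paragraph{Update time.} Blocks of rank $\ell$ start every $2^\ell$ rounds and exist for $O(2^\ell)$ rounds. So at most $\Lambda=O(\log n)$ blocks exist at any time. Choose $d=4\Lambda(z+2)\kappa$, so that a block has at most $|B|/(2\Lambda)$ certificate edges.

At the end of phase 1, at most $2^\ell(R/(2\Lambda)+D)$ edges are ineligible. A block therefore releases at most $R/(2\Lambda)+2D+1$ edges per round. Take $R=4\Lambda(D+1)$. By induction on the rounds, a new block of rank $0$ receives at most $R/2+\Lambda(2D+1)+1\le R$ edges. Every round takes $\poly(K,\log n)$ time and changes $\poly(K,\log n)$ paths.

\paragraph{Correctness.} Order the blocks by starting time, breaking ties arbitrarily. Ownership only moves to later blocks: a release goes to the newest block, and a parent is later than its children.

If a block owns an edge, then all its certificate edges are owned by later blocks. To see this, note that the block is past phase 2, so it has released each certificate edge $f$. At that moment $f$ either moved to the newest block, or had already left the block and its children. In the second case, it left through a release after the block started, or was taken over by the block's parent. In all cases its owner is later.

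We prove \eqref{eq:val} for the edges owned by each suffix of the order, by backward induction. Suppose it holds for the blocks after a given one. If more than $K$ of their edges cross $S_g$, then both counts already exceed $K$, and they can only grow. Otherwise both counts agree. In that case, if the given block owns anything, at most $K$ of its certificate edges cross $S_g$. By Lemma~\ref{lem:block}, or trivially for rank $0$, the block adds the same amount to both counts. This proves \eqref{eq:val}.

\paragraph{Counting.} Each block puts at most $\max\{2d,R\}$ paths through a tree edge, so $\mathrm{val}(g)\le\poly(K,\log n)$. Store $T$ in a top tree. Each cluster holds two histograms of $\mathrm{val}$, one for the edges on its cluster path and one for its other edges. Adding or removing a path shifts the first histogram, with a lazy tag. The histograms of a cluster are computed from those of its children by addition.

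Before a swap removes $g$, we remove the paths of all edges that are owned by blocks of rank $0$ or that this swap releases. These include all paths through $g$, since any other such path lies in the span of a dying piece. The remaining paths are unaffected by the swap, and the new tree edge starts with value $0$. We then insert the new paths.

By \eqref{eq:val}, the histograms at the root give the required counts for all $j\le K$. A random edge with a given value is found by descending the top tree. Each of these operations takes $\poly(K,\log n)$ worst-case time. \qed

\end{document}
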